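\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{question}{Question}[section]
\def\SL{\operatorname{SL}}\def\GL{\operatorname{GL}}\def\PGL{\operatorname{PGL}}
\def\SO{\operatorname{SO}}\def\PSO{\operatorname{PSO}}\def\Sp{\operatorname{Sp}}
\def\Spin{\operatorname{Spin}}\def\HSpin{\operatorname{HSpin}}\def\PGSp{\operatorname{PGSp}}
\def\Ind{\operatorname{Ind}}\def\Hom{\operatorname{Hom}}\def\Out{\operatorname{Out}}
\def\Tran{\operatorname{Tran}}\def\diag{\operatorname{diag}}
\def\A{\mathbb{A}}\def\F{\mathbb{F}}\def\Z{\mathbb{Z}}

\begin{document}

\title{Unacceptable dual groups and the failure of multiplicity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive group over a number field. We prove that if the dual group of $G$ is unacceptable, then some cuspidal representation of $G$ which is generic at every place has multiplicity at least two. One explicit family of quotients of $\SL_n$ is left out. The converse holds for semisimple groups without a factor $G_2$. For $E_8$ we obtain a tempered, everywhere generic representation of multiplicity at least $256$.
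\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a split connected reductive group over a number field $F$, with complex dual group $\hat G$. For an irreducible representation $\pi$ of $G(\A)$, let $m(\pi)$ be its multiplicity in the cuspidal spectrum. We call $\pi$ \emph{locally generic} if every $\pi_v$ has a Whittaker model. We say that $G$ has \emph{generic multiplicity one} if $m(\pi)\le1$ for all locally generic $\pi$. Following Larsen \cite{Lar}, $\hat G$ is \emph{acceptable} if two homomorphisms from a finite group to $\hat G$ are conjugate whenever they are conjugate element by element.

Yu \cite{Yu} proved that $\hat G$ is acceptable exactly when $\hat G_{\rm der}$ is a direct product of groups $\SL_n$, $\Sp_{2n}$, $\SO_{2n+1}$, $G_2$ and $\SO_4$. (He works with compact forms, which is equivalent.) He also records the expectation that motivates this classification: an unacceptable dual group should force the failure of cuspidal multiplicity one. Blasius \cite{Bl} proved this for $\SL_n$, $n\ge3$; see also Lapid \cite{Lap}. The multiplicity formulas of Arthur \cite{A13} and Xu \cite{X18} contain the phenomenon for $\SO_{2n}$ and for similitude groups, and Chenevier and Gan \cite{CG} classified the relevant pairs of homomorphisms into $\Spin_7$. Wang \cite{Wang} obtained further cases under Arthur's conjectures. We prove the expectation for all split groups outside one family, and in a stronger form.

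\begin{theorem}\label{T1}
Let $G$ be a split connected reductive group over a number field. Assume that $\hat G_{\rm der}$ has no direct factor $\SL_{2m}/\mu_2$ with $m\ge5$ prime to $6$.
\begin{enumerate}
\item[(i)] If $\hat G$ is unacceptable, then there is a locally generic representation $\pi$ with $m(\pi)\ge2$.
\item[(ii)] If $G$ is semisimple and has no factor $G_2$, then $G$ has generic multiplicity one if and only if $\hat G$ is acceptable, that is, if and only if $G$ is a direct product of groups
\[\PGL_n,\quad \SO_{2n+1},\quad \Sp_{2n},\quad \SO_4.\]
\end{enumerate}
\end{theorem}

The assumption is automatic for adjoint and for simply connected groups. For the exceptional groups we prove the following bounds.

\begin{theorem}\label{T2}
Over every number field, each split group $G$ below has a locally generic representation $\pi$, tempered at every place, with $m(\pi)\ge N$.
\[\begin{array}{c|cccccc}
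G&F_4&E_6^{ad}&E_6^{sc}&E_7^{ad}&E_7^{sc}&E_8\\\hline
N&2&3&2&4&32&256
\end{array}\]
\end{theorem}

Genericity is what ties these statements to acceptability. The group $G_2$ is acceptable and yet has unbounded cuspidal multiplicities \cite{GGJ,Ta}. Those come from non-abelian centralizers of parameters, and Arthur's conjectural formula predicts that they do not affect locally generic representations.

We now describe the proof. Yu's main tool is that acceptability passes to centralizers. Ours is an automorphic counterpart, Proposition \ref{P:cent}: if $\hat L\subset\hat G$ is the connected centralizer of a finite abelian group, then a suitable average of multiplicities on $L$ is a lower bound for a single multiplicity on $G$. As in Labesse--Langlands \cite{LL}, this comes from the stabilized trace formula. We cannot compute its stable terms, but the non-negativity of multiplicities bounds them below by the endoscopic terms, and this bound can be iterated. For $E_7$ and $E_8$ we take $L$ isogenous to a power of $\SL_2$, and the multiplicity is produced by two Hamming codes in general position. For the classical types we construct element-conjugate Galois representations with solvable image and apply known liftings. The excluded family and $G_2$ are discussed in Section \ref{S:rest}.

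We use the stabilization of the trace formula and the classification \cite{A13}. For the intertwining relations and weighted fundamental lemmas on which these rest, see \cite{AGIKMS,HD}.

\smallskip
\noindent{\it Notation and conventions.} All algebraic groups over $F$ are split, except for some endoscopic groups. We write $\Gamma_F$ for the absolute Galois group and $\sim$ for conjugacy. Homomorphisms $\Gamma_F\to Z(\hat G)$ are viewed as automorphic characters of $G(\A)$. A character $\chi$ is a \emph{self-twist} of $\pi$ if $\pi\chi\cong\pi$. We say that $G$ \emph{fails} if it does not have generic multiplicity one. The normalized Jacquet functor to a Levi subgroup $M$ is $r_M$.

If a local parameter $\phi_v$ takes values in a maximal torus, $\Ind(\phi_v)$ is the corresponding principal series. Suppose that $\hat G$ is simply connected and that the image of $\phi_v$ is finite cyclic, or an $\ell$-subgroup of a torus for a large prime $\ell$. Then its centralizer is connected by Steinberg's theorem, so $\Ind(\phi_v)$ is irreducible \cite{Ke}, hence generic. (At archimedean places all our parameters will be trivial, and the same conclusion holds.) Constituents of the restriction of a generic representation along a central isogeny are generic.

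An irreducible representation of a finite solvable group is \emph{submonomial} if it is induced from a character of a subnormal subgroup. Such a representation of $\Gamma_F$ is \emph{automorphic}, meaning that it matches a cuspidal representation of $\GL_n(\A)$ at every place \cite{AC,He}.

\section{A classification of split groups with generic multiplicity one}

\subsection{Reductions}

Let $p:G\to G'$ be a central isogeny of semisimple groups. Put $C=\ker(\hat G'\to\hat G)$ and $X=\Hom(\Gamma_F,C)$.

\begin{lemma}\label{L:res}
Let $V_1,\dots,V_N$ be irreducible spaces of cusp forms on $G'$ with $V_i\chi\perp V_j$ for all $i\ne j$ and $\chi\in X$.
\begin{enumerate}
\item[(a)] If also $V_i\chi\perp V_i$ for $\chi\neq1$, then $\bigoplus V_i|_{G(\A)}$ embeds in the cuspidal spectrum of $G$.
\item[(b)] If each $V_i$ has a nonzero $\psi$-Whittaker coefficient, then the $\psi$-generic constituents of the $V_i|_{G(\A)}$ occur in mutually orthogonal spaces of cusp forms on $G$.
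\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $p$ is a product of groups $\mu_n$. By class field theory, $G'(\A)/G'(F)p(G(\A))$ is a profinite abelian group with character group $X$. Fourier expansion on it gives, for smooth cusp forms and probability measures, the finite sum
\[\langle p^*f,p^*f'\rangle=\sum_{\chi\in X}\langle f\chi,f'\rangle.\]
So the spaces $p^*V_i$ are orthogonal, and in case (a) $p^*$ is an isometry. In case (b), $p^*V_i$ is a quotient of $V_i|_{G(\A)}$ with a nonzero Whittaker coefficient. By local uniqueness of Whittaker models, $V_i|_{G(\A)}$ has only one constituent that is $\psi$-generic at every place, so that constituent occurs in $p^*V_i$.
\end{proof}

\begin{lemma}\label{L:prod}
Let $\hat G_1$ be a connected normal subgroup of a semisimple group $\hat G$. If $G_1$ fails, so does $G$.
\end{lemma}

\begin{proof}
Let $\hat G_2\neq1$ be the complementary normal subgroup, and take $G'=G_1\times G_2$. Then $C$ embeds in $Z(\hat G_2)$. Let $\pi_1$ be locally generic with $m(\pi_1)\ge2$. Only finitely many $\chi\in X-\{1\}$ are self-twists of $\pi_1$. By Lemma \ref{L:res}(a), it suffices to find a generic cuspidal $\pi_2$ on $G_2$ having none of them as a self-twist.

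Fix a generic character $\psi$ of a maximal unipotent subgroup $U\subset G_2$. For each such $\chi$ choose a separate place $v$ at which $\chi$ and $\psi$ are unramified and $\chi_v\ne1$. Let $h_v$ be the characteristic function of a spherical double coset on which $\chi_v\ne1$. Form the Poincar\'e series of $f=\otimes f_v$, where $f_v=h_v*h_v^*$ at these places and $f_v$ is a matrix coefficient of a generic supercuspidal representation at one more place. We can arrange that all the integrals $\int_U f_v\bar\psi$ are nonzero. Indeed, at the chosen places the integral is the squared norm of $g\mapsto\int_Uh_v(ng)\bar\psi(n)dn$, which is nonzero by the Casselman--Shalika formula. After shrinking the support of $f$ at a further place, the series is a cusp form with nonzero Whittaker coefficient, as in \cite[Prop.~5.1]{Sh90}. It lies in the image of $\prod h_v$. So all the $h_v$ have nonzero eigenvalues on some generic cuspidal $\pi_2$. If $\pi_2\chi\cong\pi_2$, the eigenvalue of the corresponding $h_v$ would vanish.
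\end{proof}

The next lemma supplies all our Galois representations.

\begin{lemma}\label{L:gal}
Let $\Delta$ be a finite solvable group.
\begin{enumerate}
\item[(a)] There is a surjection $\Gamma_F\to\Delta$ under which all decomposition groups have cyclic image, and the archimedean ones have trivial image.
\item[(b)] Let $\Delta$ act on a complex torus $A$, and let $w\in\Delta$ act with minimal polynomial the $d$-th cyclotomic polynomial, $d>1$. Fix finitely many nontrivial characters of $A$. Then there are a large prime $\ell$, a place $u$ of large residue characteristic, and a lift $\Gamma_F\to A[\ell]\rtimes\Delta$ of this surjection with the following properties. At $u$ it is tame, a Frobenius element maps to $w$, and a generator of tame inertia maps to some $t\in A[\ell]$ on which none of the given characters is trivial. At every other place the image is cyclic or contained in $A[\ell]$, and at archimedean places it is trivial.
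\end{enumerate}
\end{lemma}

\begin{proof}
(a) Shafarevich's construction gives cyclic decomposition groups; see \cite{So} and \cite[Prop.~5.5]{FLN}. Write $\Delta=\Phi/R$ with $\Phi$ free of finite rank, and apply this to $\Phi/R^2$, where $R^2$ is generated by the squares in $R$. If $g\in\Phi$ has order two in $\Delta$, the free group $\langle g,R\rangle$ maps to $\Z/4$ with $R$ going into $2\Z/4$ and $g$ to a generator. Hence $g^2\notin R^2$. So complex conjugations die in $\Delta$.

(b) Let $K/F$ be the $\Delta$-extension from (a). Take a large prime $\ell\equiv1\bmod d$ and $\zeta\in\F_\ell^\times$ of order $d$. Each given character is nontrivial on the $\zeta$-eigenspace of $w$ in $A[\ell]$, so we can choose $t$ in this eigenspace. By Chebotarev, choose $u$ with Frobenius $w$ and $q_u\equiv\zeta\bmod\ell$. The pair $(w,t)$ defines a class in $H^1(F_u,A[\ell])$. We need a global class with this localization, trivial at the places ramified in $K$, and unramified at the remaining places that do not split completely in $K$.

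Let $C_K$ be the id\`ele class group of $K$. As $\ell\nmid|\Delta|$, we have $H^1(F,A[\ell])=\Hom_\Delta(C_K/C_K^\ell,A[\ell])$. Let $B$ be the product of the groups $(K\otimes F_v)^\times$, for $v=u$ and $v$ ramified in $K$, and of their unit groups at the remaining non-split places. Our conditions prescribe an equivariant homomorphism on the compact group $B/B^\ell$. This group injects into $C_K/C_K^\ell$, because an element of $K^\times$ that is a local $\ell$-th power at a set of primes of density one is an $\ell$-th power. Extend the homomorphism and average over $\Delta$.
\end{proof}

We use the following known results on classical groups.

\begin{theorem}\label{T:cl}
Let $H$ be $\SO_{2k+1}$, $\Sp_{2k}$ or $\SO_{2k}$. Let $\tau:\Gamma_F\to\hat H$ be a sum of distinct irreducible automorphic representations, each self-dual of the type of $\hat H$.
\begin{enumerate}
\item[(i)] \textup{(\cite{GRS,A13})} There is a globally generic cuspidal $\sigma$ with each $\sigma_v$ in the packet of $\tau_v$. If $\tau_v$ takes values in a torus, $\sigma_v$ is the generic constituent of $\Ind(\tau_v)$, up to the outer automorphism when $H=\SO_{2k}$.
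\item[(ii)] \textup{(\cite[Thm.~1.5.2]{A13})} If $H=\SO_{2k}$, all summands of $\tau$ have even dimension, and every $\sigma_v$ is fixed by the outer automorphism, then $m(\sigma)=2$.
\item[(iii)] \textup{(\cite[Prop.~1.7]{X18}, \cite[\S6]{X16})} Let $H\ne\SO_{2k+1}$ and let $\sigma$ have trivial central character. Then $\sigma$ occurs in the restriction of a cuspidal representation $\tilde\sigma$ of the adjoint group. Suppose that a quadratic character $\chi$, composed with the similitude factor, is a self-twist of $\tilde\sigma$, and that $\chi$ is not a product of determinants of summands of $\tau$. Then $m(\tilde\sigma)\ge2$.
\end{enumerate}
\end{theorem}

The sources for (ii) and (iii) count discrete multiplicities. These equal the cuspidal ones, since the archimedean components are tempered \cite{Wal}.

\subsection{Passing to a centralizer}\label{S:cent}

Let $\hat G$ be semisimple with maximal torus $\hat T$, and let $T$ be the split torus dual to $\hat T$. The letter $H$ runs over the finitely many split groups dual to connected semisimple subgroups of $\hat G$ containing $\hat T$. Write $W_H$ for the Weyl group. An elliptic endoscopic datum of $H$ whose group is split is a pair $(H',s)$, where $\hat H'=Z_{\hat H}(s)^0$ is semisimple, with the obvious $L$-embedding. We use Whittaker-normalized transfer factors and write $\Tran$ for the transfer of stable virtual characters.

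We recall Hiraga's theorem \cite[Thm.~5.6]{Hi}. Over a $p$-adic field, $r_M(\Tran\Theta)$ is the sum of the transfers to $M$ of the stable characters $r_{M'}(\Theta)$. Here $M'$ runs over the Levi subgroups of $H'$ cut out by Weyl conjugates of $M$, indexed by double cosets, and each $M'$ is an endoscopic group of $M$.

Fix a finite place $u$ of large residue characteristic and a finite set $\Sigma$ of other finite places. We always take $\Sigma$ large enough that two conditions hold. First, the fundamental lemma for the spherical Hecke algebra \cite{Ngo,Ha} applies at the finite places outside $\Sigma\cup\{u\}$. Second, every non-split elliptic datum of an $H$ that is unramified at all finite $v\ne u$ is non-split at some place of $\Sigma$. There are only finitely many such data.

A \emph{family} $y=(y_v)_{v\ne u}$ for $H$ consists of $W_H$-orbits of unitary characters of $T(F_v)$, unramified for finite $v\notin\Sigma$ and trivial for $v\mid\infty$. It determines linear forms $e_{y_v}$ on virtual representations of $H(F_v)$. For irreducible $\pi_v$ put
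\[e_{y_v}(\pi_v)=\begin{cases}
1&\text{if $v\notin\Sigma$ and $\pi_v$ is spherical with parameter $y_v$},\\
\dim r_T(\pi_v)/|W_H|&\text{if $v\in\Sigma$ and $\pi_v$ has cuspidal support $y_v$},\\
0&\text{otherwise.}\end{cases}\]
These forms are non-negative on representations, and $e_{y_v}(\Ind(y_v))=1$. Apply $\bigotimes_{v\ne u}e_{y_v}$ to the discrete part of the trace formula of $H$ and to its stable part. We obtain virtual representations $I_H(y)$ and $S_H(y)$ of $H(F_u)$, with finitely many terms of each depth.

\begin{lemma}\label{L:tf}
With the first sum over the split elliptic data of $H$,
\[I_H(y)=\sum_{(H',s)}\frac1{[Z(\hat H'):Z(\hat H)]\,|\Out(H',s)|}\sum_{y'\mapsto y}\Tran S_{H'}(y').\]
\end{lemma}

\begin{proof}
Use the stabilized trace formula \cite{A03}, separated by archimedean and Satake parameters as in \cite[\S3.3]{A13}. For split data it suffices to check that $e_{y_v}\circ\Tran=\sum_{y'_v\mapsto y_v}e_{y_v'}$.

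For finite $v\notin\Sigma$ this is the fundamental lemma. For $v\in\Sigma$ it is Hiraga's theorem with $M=T$, where the sum has $|W_H|/|W_{H'}|$ terms, each a Weyl translate of $r_T(\Theta)$. For $v\mid\infty$, a tempered packet contains a spherical representation exactly when its parameter is trivial on the maximal compact subgroup of the Weil group, and it then consists of one principal series. This condition is the same for $H'$ and for $H$. So by Shelstad's character identities \cite{She}, a spherical function transfers to the spherical function with the same spherical transform.

A non-split datum contributes nothing. Either it is non-split at some $v\in\Sigma$, where $r_T\circ\Tran=0$. Or it is ramified at a finite place outside $\Sigma\cup\{u\}$, where spherical functions transfer to zero \cite[Prop.~7.5]{Ko}.
\end{proof}

We turn to the place $u$. In this paragraph and the next lemma $H$ may be any split reductive group. A parameter $\phi_u$ is \emph{regular elliptic} if it is tame, the centralizer of inertia is a maximal torus $\hat T$, and the centralizer $\mathcal S\subset\hat T$ of $\phi_u$ is finite modulo $Z(\hat H)$. DeBacker and Reeder \cite{DR} attach to it a packet $\Pi_H$ of depth-zero supercuspidal representations, in bijection with the characters $\langle\cdot,\pi\rangle$ of $\mathcal S/Z(\hat H)$. The trivial character corresponds to a generic representation $\pi_1$. For a virtual representation $\Theta$ put
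\[c_s(\Theta)=\frac1{|\Pi_H|}\sum_{\pi\in\Pi_H}\overline{\langle s,\pi\rangle}\,[\Theta:\pi],\qquad\text{so that}\qquad[\Theta:\pi_1]=\sum_{s\in\mathcal S/Z(\hat H)}c_s(\Theta).\]
For $s\in\mathcal S$ put $\hat H_s=Z_{\hat H}(s)^0$.

\begin{lemma}\label{L:loc}
Let $\Theta'$ be a stable virtual character of a split endoscopic datum of $H$. Then $c_s(\Tran\Theta')=0$ unless $\phi_u$ takes values in $\hat H_s$ and the datum is equivalent to $(H_s,s)$. For that datum,
\[c_s(\Tran\Theta')=\sum_{a\in\Out(H_s,s)}c_1(a\Theta'),\]
where $c_1$ refers to the packet $\Pi_{H_s}$.
\end{lemma}

\begin{proof}
By Kaletha \cite{Ka}, $\Theta_s=\sum\langle s,\pi\rangle\pi$ is the transfer of the stable character $\Theta''$ of the packet of $\phi_u$ on the endoscopic datum attached to $(\phi_u,s)$. This datum is split exactly when $\phi_u$ takes values in $\hat H_s$. Now $|\Pi_H|c_s(\Theta)$ is the elliptic inner product $\langle\Theta,\Theta_s\rangle$. By Arthur \cite[\S\S3, 6]{A96}, transfers from inequivalent data are orthogonal, and for one elliptic datum
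\[\langle\Tran\Theta',\Tran\Theta''\rangle=\kappa\sum_a\langle a\Theta',\Theta''\rangle\]
with a constant $\kappa$. Since $\mathcal S\subset\hat H_s$, no $a\ne1$ fixes the $\hat H_s$-class of $\phi_u$. Taking $\Theta'=\Theta''$ therefore gives $\kappa=|\Pi_H|/|\Pi_{H_s}|$.
\end{proof}

\begin{proposition}\label{P:cent}
Let $\hat L\supset\hat T$ be a connected semisimple subgroup of $\hat G$ with $Z_{\hat G}(Z(\hat L))^0=\hat L$. Let $\phi_u$ take values in $\hat L$ and be regular elliptic for $\hat G$. Let $y$ be a family for $L$, with image $x$ for $G$. Then there is a representation $\pi$ of $G(\A)$ such that $\pi_u=\pi_1$, each other $\pi_v$ is a constituent of $\Ind(x_v)$, and
\[m(\pi)\ge c_1(I_L(y)).\]
\end{proposition}

\begin{proof}
Only the cuspidal spectrum contributes supercuspidal representations to $I_H(z)$, for any family $z$. Their coefficients are therefore non-negative. Writing $\sigma_H(z)=c_1(I_H(z))$, we get
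\begin{equation}\label{E:dom}
|c_s(I_H(z))|\le\sigma_H(z).
\end{equation}
Lemmas \ref{L:tf} and \ref{L:loc} with $s=1$ show that $\sigma_H(z)=c_1(S_H(z))$. For general $s$ they give $c_s(I_H(z))=0$ if $\phi_u$ does not take values in $\hat H_s$, and otherwise
\begin{equation}\label{E:end}
c_s(I_H(z))=\frac1{[Z(\hat H_s):Z(\hat H)]}\sum_{z'\mapsto z}\sigma_{H_s}(z').
\end{equation}
Here the factor $|\Out|$ has cancelled, because $\Out(H_s,s)$ permutes the families $z'$. In particular every $c_s(I_H(z))$ is non-negative.

For $\hat H\supset\hat L$ let $y_H$ be the image of $y$. We claim that
\[\sigma_H(y_H)\ge\sigma_L(y)/[Z(\hat L):Z(\hat H)].\]
If $Z(\hat H)=Z(\hat L)$ then $H=L$. Otherwise choose $s\in Z(\hat L)-Z(\hat H)$, so that $\hat L\subset\hat H_s\subsetneq\hat H$. The claim for $H$ follows from the claim for $H_s$ by \eqref{E:dom} and \eqref{E:end}, and we conclude by induction on the dimension.

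By the claim and \eqref{E:end}, $c_s(I_G(x))\ge\sigma_L(y)/[Z(\hat L):Z(\hat G)]$ for every $s\in Z(\hat L)$. Summing over $s$ gives $[I_G(x):\pi_1]\ge\sigma_L(y)$. The left side is $\sum m(\pi)\prod_{v\neq u}e_{x_v}(\pi_v)$, over the finitely many $\pi$ with $\pi_u=\pi_1$ and nonzero weight. These weights have sum at most one.
\end{proof}

\subsection{Examples of groups with generic multiplicity one}

The following is a combination of known results.

\begin{proposition}\label{P:yes}
Direct products of groups $\PGL_n$, $\SO_{2n+1}$, $\Sp_{2n}$ and $\SO_4$ have generic multiplicity one.
\end{proposition}

\begin{proof}
Multiplicities are multiplicative in direct products. For $\PGL_n$ see \cite{Sha}, and for $\SO_4$ see \cite[\S6]{LM}. For the other two groups, genericity of the unramified components forces the Arthur parameter to be trivial on $\SL_2$ \cite{Sh11}. The local packets of such a parameter have no multiplicities, so $m(\pi)\le1$ by \cite[Thms.~1.5.1, 1.5.2]{A13}.
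\end{proof}

\subsection{Examples of failure: classical types}

Let $\hat G=(\prod\hat G_i)/Z$, where each $\hat G_i$ is $\SL_{n_i}$ or $\Sp_{n_i}$ and $Z$ is central. A \emph{pair} for $\hat G$ consists of homomorphisms $\tau,\tau'$ from a finite solvable group $\Delta$ to $\prod\hat G_i$ such that:
\begin{enumerate}
\item for each $\gamma\in\Delta$, $\tau'(\gamma)\sim z\tau(\gamma)$ for some $z\in Z$;
\item $\tau'$ is not conjugate to $\tau\chi$ for any $\chi\in\Hom(\Delta,Z)$;
\item each component in an $\SL_{n_i}$ is irreducible and submonomial, and each component in an $\Sp_{n_i}$ is a sum of distinct irreducible, symplectic, submonomial representations.
\end{enumerate}

\begin{lemma}\label{L:pair}
If $\hat G$ has a pair, then $G$ fails.
\end{lemma}

\begin{proof}
Realize $\Delta$ by Lemma \ref{L:gal}(a). Theorem \ref{T:cl}(i) gives globally generic cuspidal spaces $V,V'$ on the adjoint group, with local components $\Ind(\tau_v)$ and $\Ind(\tau'_v)$. The decomposition groups are cyclic, so (1) gives $\tau'_v\sim\tau_v\chi_v$ with $\chi_v$ valued in $Z$. Hence $V$ and $V'$ have isomorphic restrictions to $G(\A)$. If $V\chi\cong V'$ with $\chi\in\Hom(\Gamma_F,Z)$, then $\tau\chi\sim\tau'$ by Chebotarev. Then $\chi$ factors through $\Delta$, contradicting (2). Now apply Lemma \ref{L:res}(b).
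\end{proof}

A component in $\SL_n$ can be \emph{enlarged} to one in $\SL_{nm}$. To do this, multiply $\Delta$ by an irreducible finite nilpotent subgroup of $\SL_m$, and tensor the component of both $\tau$ and $\tau'$ with its standard representation. Conditions (1)--(3) persist, with $Z$ viewed as a group of tuples of scalars; for (2), restrict to $\Delta$. We use this without comment.

\begin{example}[after Blasius \cite{Bl}]\label{X:odd}
Suppose that $Z$ contains an element $z$ of odd prime order $p$, all of whose components are nontrivial. Then $\hat G$ has a pair.
\end{example}

\begin{proof}
Write $z=(\zeta^{a_i})$. Let $\Delta$ be the Heisenberg group of order $p^3$ and exponent $p$, and let $\rho_a$ be its $p$-dimensional representation on which a fixed central generator acts by $\zeta^a$. Take $\tau=(\rho_{a_i})$ and $\tau'=(\rho_{-a_i})$. A non-central element has characteristic polynomial $X^p-1$ in every $\rho_a$. On the center, $\tau$ and $\tau'$ differ by powers of $z$. This gives (1). The center is the commutator subgroup, which gives (2).
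\end{proof}

In the next two examples $Z$ is a $2$-group whose only involution is $z=(-1,\dots,-1)$. We count a factor $\SL_{n}$ as one \emph{block}, and a factor $\Sp_{2m}$ as $m$ blocks.

\begin{example}[after {\cite[Example 2.2]{Yu}}]\label{X:three}
If there are $k\ge3$ blocks, then $\hat G$ has a pair.
\end{example}

\begin{proof}
Let $\tilde S_3\subset\SL_2$ be the preimage of $S_3\subset\PGL_2$. Let $\rho_i$ and $\omega_i$ be the standard representation and the sign character of the $i$-th factor of $\tilde S_3^k$. Define $\Delta\subset\tilde S_3^k$ by $\omega_1\omega_2\omega_3=1$ and $\omega_3=\dots=\omega_k$. Distribute
\[(\rho_1,\dots,\rho_k)\quad\text{and}\quad(\rho_1,\rho_2,\rho_3\omega_1,\dots,\rho_k\omega_1)\]
over the blocks to get $\tau$ and $\tau'$. Note that $\rho_i(\gamma)\sim-\rho_i(\gamma)$ when $\omega_i(\gamma)=-1$. If $\omega_1(\gamma)=-1$, then either $\omega_3(\gamma)=-1$ and $\tau'(\gamma)\sim\tau(\gamma)$, or $\omega_2(\gamma)=-1$ and $\tau'(\gamma)\sim z\tau(\gamma)$. This gives (1).

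Suppose $\tau'\sim\tau\chi$. By determinants, $\chi$ takes values in $\langle z\rangle$. The $\rho_i$ have distinct projective kernels, so they match one by one. The first two give $\chi\in\langle\omega_1\rangle\cap\langle\omega_2\rangle=1$. The third then gives $\omega_1\in\langle\omega_3\rangle$, which is false.
\end{proof}

\begin{example}\label{X:two}
The group $\hat G$ has a pair in each of these cases: $\prod\hat G_i=\SL_{2a}\times\SL_{2b}$ with $b\ge2$; $\prod\hat G_i=\SL_n$ with $4\mid n$; $\prod\hat G_i=\SL_n$ with $6\mid n$.
\end{example}

\begin{proof}
Let $p$ be a prime dividing $b$ in the first case, and let $p=2$ in the second. Let $R\subset\SL_p$ be the Heisenberg group (the quaternion group if $p=2$), with central generator $c$. Fix a surjection $\kappa:R\to\mu_p$. All elements outside $\ker\kappa$ have the same characteristic polynomial. Put
\[\Delta_0=\{(r_1,r_2,\alpha)\in R\times R\times\mu_{4p}:\ \kappa(r_1)=\alpha^4=\kappa(r_2)^{-1}\}.\]
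Let $\Delta=\langle\Delta_0,j\rangle$, where $j^2=(1,1,-1)$ and $j$ acts by $(r_1,r_2,\alpha)\mapsto(r_2,r_1,\alpha^{-1})$. Inducing from $\Delta_0$, put
\[\tau_1=\Ind\alpha,\qquad\tau_2=\Ind(\alpha r_1),\qquad\tau_2'=\Ind(\alpha^{-1}r_1).\]
These are irreducible, submonomial and of determinant one.

If $\gamma\notin\Delta_0$, then $\alpha(\gamma^2)=-1$, so $\tau_2'(\gamma)\sim\tau_2(\gamma)$. For $\gamma=(r_1,r_2,\alpha)$ we compare $\alpha r_1\oplus\alpha^{-1}r_2$ with $\alpha^{-1}r_1\oplus\alpha r_2$. They are conjugate if $\alpha^4\ne1$, since then $r_1\sim r_2$. They are equal if $\alpha=\pm1$. If $\alpha=\pm i$ they are opposite, and $\tau_1(\gamma)\sim-\tau_1(\gamma)$. So (1) holds both for $(\tau_1,\tau_2),(\tau_1,\tau_2')$ and for $\tau_2,\tau_2'$.

The representations $\tau_2$ and $\tau_2'$ are inequivalent on the subgroup generated by $(c,1,1)$ and $(1,1,i)$. For $p=2$ this subgroup lies in $[\Delta,\Delta]$, which gives (2) in the second case. In the first case $Z$ embeds in each factor, and the only self-twists of $\tau_1$ are the characters of $\Delta/\Delta_0$. These are also self-twists of $\tau_2$, so (2) holds again.

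In the third case let $\Delta_0$ be the group of Example \ref{X:three} with $k=3$, and let $\Delta=\Delta_0\rtimes\Z/3$, permuting the factors. Put $\tau=\Ind\rho_1$ and $\tau'=\Ind(\rho_1\omega_2)$. Outside $\Delta_0$ they are conjugate element by element, since $\omega_2(\gamma^3)=1$. For $\gamma\in\Delta_0$, either all $\omega_i(\gamma)=1$, or two of the three $\rho_i(\gamma)$ are conjugate to their negatives. So $\tau'(\gamma)\sim\pm\tau(\gamma)$. If $\tau'\cong\tau\chi$, then $\chi|_{\Delta_0}$ is $\omega_2$ or $\omega_3$, and neither is invariant under $\Z/3$.
\end{proof}

\begin{example}\label{X:yu}
The group $\SL_2^3/\langle(1,-1,-1),(-1,1,-1)\rangle$ has a pair.
\end{example}

\begin{proof}
Yu \cite[Example 2.3]{Yu} gives a finite $2$-subgroup of the compact form whose inclusion is element-conjugate, but not conjugate, to its twist by a central quadratic character. Let $\Delta$ be its preimage in $\SL_2^3$. Take for $\tau$ the inclusion, and obtain $\tau'$ by twisting the first component. Each projection of $\Delta$ contains the quaternions $\mathbf j$ and $(1+\mathbf i)/\sqrt2$, so it is irreducible.
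\end{proof}

We next treat the orthogonal types. We view $S_3$ as a subgroup of $\mathrm O_2$.

\begin{example}\label{X:so}
If $\hat G=\SO_{2k}$ or $\PSO_{2k}$ with $k\ge4$, then $G$ fails.
\end{example}

\begin{proof}
Let $E\subset\mathrm O_2$ be dihedral of order $8$, and let $\kappa$ be a character of $E$ that is $-1$ on the rotations of order $4$. Define $\Delta\subset E^3\times S_3^{k-3}$ by $\prod\det g_i=1$ and $\kappa(g_1)\kappa(g_2)\kappa(g_3)=1$. Realize it by Lemma \ref{L:gal}(a), and let $\tau:\Gamma_F\to\SO_{2k}$ be the resulting representation.

The elements $g_1,g_2,g_3$ cannot all be rotations of order $4$. So each $\tau(\gamma)$ has an eigenvalue $\pm1$, and commutes with a reflection. Hence the generic constituent of each $\Ind(\tau_v)$ is fixed by the pinned outer automorphism. By Theorem \ref{T:cl}(ii), $m(\sigma)=2$.

The group $\Delta$ surjects onto the product of any two factors. So a self-twist of $\tau$ fixes each summand, and is trivial. Lemma \ref{L:res}(a) now gives the result for $G=\Spin_{2k}$.
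\end{proof}

\begin{example}\label{X:spin}
If $\hat G=\Spin_n$ with $n\ge7$, or $\hat G=\HSpin_{4k}$ with $k\geq3$, then $G$ fails.
\end{example}

\begin{proof}
Write $n=2r$ or $2r+1$. Let $\rho_i$ and $\omega_i$ be the standard representation and the sign character of the $i$-th factor of $S_3^r$. Take the subgroup defined by $\omega_1\omega_2\omega_3=1$ and, if $n$ is even, by $\omega_3\cdots\omega_r=1$. Embed it in $\SO_n$ by
\[\tau=(\rho_1\otimes\rho_2)\oplus\rho_3\oplus\dots\oplus\rho_r,\]
adding the character $\omega_3\cdots\omega_r$ if $n$ is odd. Realize its preimage in $\Spin_n$ by Lemma \ref{L:gal}(a), and let $\phi:\Gamma_F\to\Spin_n$ be the result.

If $\omega_1(\gamma)=-1$, then $\rho_3(\gamma)$ is a reflection or $(\rho_1\otimes\rho_2)(\gamma)$ is a tensor product of two reflections. So $\tau(\gamma)$ has unit eigenvectors $e_+,e_-$ with eigenvalues $1,-1$. The element $e_+e_-\in\Spin_n$ conjugates $\phi(\gamma)$ to $-\phi(\gamma)$. Thus $\phi_v\omega_1\sim\phi_v$ for all $v$.

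Let $\sigma$ be as in Theorem \ref{T:cl}(i). Up to the outer automorphism, $\sigma_v$ occurs in the restriction of the irreducible representation $\Ind(\phi_v)$ of the adjoint group. So $\sigma$ has trivial central character, and $\tilde\sigma_v$ is, up to the same automorphism, a quadratic twist of $\Ind(\phi_v)$. Hence $\tilde\sigma$ is locally generic and has the self-twist $\omega_1$. The determinants of the summands of $\tau$ generate $\langle\omega_3,\dots,\omega_r\rangle$, which does not contain $\omega_1$. So $m(\tilde\sigma)\ge2$ by Theorem \ref{T:cl}(iii).

For $n=4k\ge12$, a self-twist of $\tau$ lies in $\langle\omega_3\rangle\cap\langle\omega_4\rangle=1$. The kernel of $\Spin_n\to\HSpin_n$ maps isomorphically onto $\{\pm1\}\subset\SO_n$. So Lemma \ref{L:res}(a) applies to the two copies of $\tilde\sigma$.
\end{proof}

\subsection{Examples of failure: exceptional types}

The three examples below prove Theorem \ref{T2}. In each of them $\Sigma$ contains all places $v\ne u$ at which the representations under discussion ramify.

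\begin{example}\label{X:code}
Theorem \ref{T2} holds for $E_6^{ad}$, $E_7^{ad}$, $E_7^{sc}$ and $E_8$.
\end{example}

\begin{proof}
Let $\mathcal H,\mathcal H'\subset\F_2^7$ be the cyclic Hamming codes generated by $1+x+x^3$ and $1+x^2+x^3$, and let $\bar{\mathcal H},\bar{\mathcal H}'\subset\F_2^8$ be their extensions. (This pair is familiar from Turyn's construction of the Golay code.) In each length the two codes meet in $\{0,\mathbf1\}$, where $\mathbf 1=(1,\dots,1)$.

Identify the center of $\SL_p^r$ with $\F_p^r$. The root subsystems $A_2^3$, $A_1^7$ and $A_1^8$ give subgroups $\hat L=\SL_p^r/C$ of $\hat G$ as in the table, which also fixes a second code $D$.
\[\begin{array}{c|cccc}
G&p&r&C&D\\\hline
E_6^{ad}&3&3&\langle\mathbf1\rangle&\mathbf1^\perp\\
E_7^{ad}&2&7&\mathcal H^\perp&\mathcal H'\\
E_7^{sc}&2&7&\mathcal H&\mathcal H'\\
E_8&2&8&\bar{\mathcal H}&\bar{\mathcal H}'
\end{array}\]
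The only roots of $\hat G$ in the root lattice of $\hat L$ are those of $\hat L$. So $\hat L$ satisfies the hypothesis of Proposition \ref{P:cent}.

\emph{Step 1: a count.} For $a\in\F_p^r$ define $\lambda_a:D\to\F_p^r$ by $\lambda_a(d)=(a_id_i)$. We claim that $\lambda_a(D)\subset C$ only for $a=0$. For $E_6$, test on the words of weight two. In the binary cases $a=\lambda_a(\mathbf1)$ lies in $\mathcal H$ or $\bar{\mathcal H}$, and $a\ne\mathbf1$. If $a\ne0$, it has minimal support in that code, so $\lambda_a(d)\in\{0,a\}$ for all $d$. This is impossible, because the coordinates are distinct linear forms on $D$.

Let $\Lambda$ be the space of linear maps $\lambda:D\to\F_p^r$ such that, for each $d$, $\lambda(d)\in\lambda_a(d)+C$ for some $a$. Equivalently, $c\cdot\lambda(d)=0$ whenever $c\in C^\perp$ and $d\in D$ have disjoint supports. Let $e$ be the number of such pairs with $c,d\ne0$. The space $\Lambda$ contains $\Lambda_0=\Hom(D,C)\oplus\{\lambda_a\}$, and
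\[\dim\Lambda/\Lambda_0\ge(r-\dim C)\dim D-r-e.\]
For $E_6$ we have $e=0$, as all nonzero words have weight at least two. In the binary cases $c$ and $d$ cannot be complementary, since $d=c+\mathbf1$ would lie in both Hamming codes. So $e=0$ for $E_7^{sc}$ and $E_8$. For $E_7^{ad}$ both words have weight three and $d$ determines $c$, so $e\le7$. The four lower bounds are $1,2,5,8$. Thus $|\Lambda/\Lambda_0|\ge N$.

\emph{Step 2: multiplicities on $L$.} Let $n\in\SL_p$ be a cyclic permutation matrix if $p=3$, and $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ if $p=2$. Let $\Delta$ be the preimage of $D$ under $\langle n\rangle^r\to\F_p^r$. Apply Lemma \ref{L:gal}(b) to the diagonal torus of $\SL_p^r$, the element $w=(n,\dots,n)$ and the roots of $\hat G$. We obtain $\tau=(\tau_i):\Gamma_F\to\SL_p^r$. Its image $\phi$ in $\hat L$ is regular elliptic for $\hat G$ at $u$.

Each $\tau_i$ is irreducible and is induced from the kernel of the $i$-th coordinate of $\Gamma_F\to D$. Its projective image has order divisible by $\ell$, so its self-twists are just the powers of that coordinate. Hence the self-twists of $\tau$ are the $\lambda_a$.

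Let $\lambda$ run over representatives of $\Lambda/\Lambda_0$, and let $V_\lambda$ be the cuspidal representation of $\PGL_p^r$ attached to $\tau\lambda$. By Step 1 these satisfy the hypotheses of Lemma \ref{L:res}(a) for $L\to\PGL_p^r$. Every decomposition group has cyclic image in $D$. So by the definition of $\Lambda$, $(\tau\lambda)_v$ is conjugate to a twist of $\tau_v$ by a character with values in $C$. Therefore all the $V_\lambda$ have the same restriction to $L(\A)$. At $v\ne u$ it is $\Ind(\phi_v)$. At $u$ it is the restriction of a depth-zero supercuspidal representation of $\PGL_p^r$, which is the sum of the members of $\Pi_L$. With $y_v=\phi_v$, we conclude that $c_1(I_L(y))\ge N$.

\emph{Step 3.} Proposition \ref{P:cent} gives $\pi$ with $m(\pi)\ge N$. It is tempered, and $\pi_u$ is generic. For $v\ne u$, the parameter $\phi_v$ lifts to the simply connected cover of $\hat G$, with image cyclic or an $\ell$-subgroup of a torus. So all constituents of $\Ind(\phi_v)$ are generic.
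\end{proof}

\begin{example}\label{X:f4}
Theorem \ref{T2} holds for $F_4$.
\end{example}

\begin{proof}
Take $\hat L=\Spin_9$, so that $L=\PGSp_8$. Let $D$ be the group of order $16$ of maps $x\mapsto3^ax+b$ of $\Z/8$. It permutes a basis $(e_x)$ of an orthogonal space in which the $e_x,e_{x+4}$ are hyperbolic pairs. Embed $D$ in $\SO_9$ by adding the determinant, and let $\Delta$ be its preimage in $\Spin_9$. A lift $w$ of $x\mapsto x+1$ acts on $\hat T$ with minimal polynomial $X^4+1$. Lemma \ref{L:gal}(b), applied with the roots of $F_4$, gives $\phi:\Gamma_F\to\Spin_9$, regular elliptic for $F_4$ at $u$. The group $\mathcal S=\hat T^w$ has order two, so it equals $Z(\hat L)$ and $\Pi_L$ has a single member.

The standard representation of $\phi$ is $\tau=\tau_8\oplus\det\tau_8$, with $\tau_8$ irreducible and submonomial. Let $\chi$ be the character $(-1)^a$ of $D$. As $\chi(w)=1$ and $\det\tau_8(w)=-1$, it is not a power of $\det\tau_8$.

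Each map $x\mapsto3x+b$ has an orbit stable under $x\mapsto x+4$. Indeed, for even $b$ we can solve $3x+b=x+4$, and for odd $b$ the square of the map is $x\mapsto x+4$. The weights of $\hat T$ along such an orbit have product one. So if $\chi(\gamma)=-1$, then $\tau(\gamma)$ has both eigenvalues $\pm1$. As in Example \ref{X:spin}, $\phi_v\chi\sim\phi_v$ at the places with cyclic image. At all other places, including $u$, $\chi_v=1$.

Let $\sigma$ be given by Theorem \ref{T:cl}(i). For $\Sp_{8}$, the packet of the regular elliptic parameter $\tau_u$ is the DeBacker--Reeder packet, by Lust and Stevens \cite{LS}. So $\sigma_u$ occurs in the restriction of the member of $\Pi_L$. For $v\ne u$, $\sigma_v$ occurs in the restriction of $\Ind(\phi_v)$. Hence $\tilde\sigma$ exists, and $\tilde\sigma_v$ is attached to $\phi_v\epsilon_v$ for some character $\epsilon_v$ with values in $Z(\hat L)$. By Theorem \ref{T:cl}(iii), $m(\tilde\sigma)\ge2$. After a global quadratic twist we may assume that $\epsilon_v=1$ for $v\mid\infty$.

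The parameter $\phi_u\epsilon_u$ is still regular elliptic for $F_4$, with a singleton packet on $L$. For this parameter and $y_v=\phi_v\epsilon_v$ we have $c_1(I_L(y))\ge2$, and Proposition \ref{P:cent} gives $m(\pi)\ge2$. It remains to see that $\Ind(y_v)$ is irreducible on $F_4$. If the image of $y_v$ does not contain $Z(\hat L)$, it is cyclic or an $\ell$-subgroup of a torus. If it does, its centralizer in $F_4$ is the centralizer of $\phi_v$ in $\Spin_9$. In both cases the centralizer is connected.
\end{proof}

In the last example there is no supercuspidal place, and we work with a Levi subgroup instead.

\begin{example}\label{X:e6}
Theorem \ref{T2} holds for $E_6^{sc}$.
\end{example}

\begin{proof}
In this proof $G$ denotes the \emph{adjoint} group. Then $\hat G$ contains $\hat L=(\SL_2\times\SL_6)/\mu_2$, and $Z(\hat G)=\{(1,\zeta I):\zeta^3=1\}$. We construct two cuspidal representations of $G$ and restrict them.

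\emph{Step 1: two parameters.} Let $R\subset\SL_3$ be generated by the Heisenberg group of order $27$ and the negative of a transposition matrix. Each $g\in R$ satisfies $\bar g\sim\zeta g$ for a cube root of unity $\zeta$. Moreover $R/[R,R]$ has order two, and $[R,R]$ contains the scalars $\mu_3$.

Let $n=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Apply Lemma \ref{L:gal}(b) to $\Delta=R\times\langle n\rangle\times\langle n\rangle$, the diagonal torus $A$ of $\SL_2^2$, and $w=(\diag(1,\zeta,\zeta^2),n,n)$ with $\zeta\neq1$. We get $\rho:\Gamma_F\to R$ and dihedral representations $\beta_1,\beta_2$. Put
\[\phi=(\beta_1,\rho\otimes\beta_2),\qquad\phi'=(\beta_1,\bar\rho\otimes\beta_2).\]
The representations $\rho$ and $\bar\rho$ are induced from a cubic field, so they are automorphic \cite[\S14]{JPSS}. By quadratic base change and induction, so are the irreducible representations $\rho\otimes\beta_2$ and $\bar\rho\otimes\beta_2$.

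Let $T_2$ be the torus of elements $(1,d\otimes I_2)$ with $d\in\SL_3$ diagonal, and let $\hat M=Z_{\hat G}(T_2)$. This is a Levi subgroup of type $D_4$, and its relative Weyl group $S_3$ permutes the entries of $d$. The roots of $\hat M$ are nontrivial on $A$; we use them as the characters in Lemma \ref{L:gal}(b). Then $\phi_u$ is regular elliptic for $M$. Its image in $\hat M/\hat M_{\rm der}=T_2/T_2[2]$ has trivial stabilizer in $S_3$. So the central character of $\pi_1\in\Pi_M$ has trivial stabilizer, and $\Ind_M^G\pi_1$ is irreducible and generic.

We will show that the representation
\[\pi=\Ind_M^G\pi_1\otimes\bigotimes_{v\ne u}\Ind(\phi_v)\]
is cuspidal. Let $x$ be the family $(\phi_v)$.

\emph{Step 2: no Eisenstein terms.} Let $H$ be $G$ or a split elliptic endoscopic group of $G$, and let $y\mapsto x$. Let $M'\subset H$ be a Levi subgroup that is elliptic endoscopic for $M$. We claim that only cusp forms contribute to $I_H(y)$ representations with cuspidal support on $M'$.

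Any other contribution is a subquotient of a representation induced from a cuspidal representation of a proper Levi subgroup $H_1$, which we may take to contain $M'$. Up to conjugacy $Z(\hat H_1)^0$ is a nontrivial subtorus of $T_2$. So $\hat H_1$ lies in a Levi subgroup of $\hat G$ of type $D_4$ or $D_5$, and stabilizes a line in the $27$-dimensional representation. The central character of the cuspidal representation then gives a Hecke character $\nu$ such that $\nu(\mathrm{Frob}_v)$ is an eigenvalue of $\phi(\mathrm{Frob}_v)$ on this representation for almost all $v$. Thus $\nu$ has finite order, and by Chebotarev $\nu(\gamma)$ is an eigenvalue of $\phi(\gamma)$ for every $\gamma\in\Gamma_F$. But there is a product of commutators $\gamma$ such that $\phi(\gamma)$ generates $Z(\hat G)$. It acts by a scalar different from $1$, while $\nu(\gamma)=1$. This proves the claim.

\emph{Step 3: positivity.} For $s\in\mathcal S/Z(\hat M)$ put $b_s=c_s\circ r_M$. By Step 2, $b_1(I_G(x))\ge0$. Let $s\ne1$, and apply $b_s$ to Lemma \ref{L:tf}. The term $S_G(x)$ contributes zero, as its Jacquet module is stable.

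Every proper split elliptic endoscopic group $H$ of $G$ has type $A_1A_5$ or $A_2^3$. It has no proper split elliptic datum of its own, so $S_H(y)=I_H(y)$. By Hiraga's theorem and Lemma \ref{L:loc}, $b_s(\Tran I_H(y))$ is a non-negative combination of multiplicities of supercuspidal representations in Jacquet modules $r_{M'}I_H(y)$. These multiplicities are non-negative by Step 2. Hence $b_s(I_G(x))\ge0$.

The inequality is strict for $s=(-1,I)$, whose centralizer is $\hat L$. Indeed, $\beta_1$ and $\rho\otimes\beta_2$ have no common nontrivial self-twist. By Lemma \ref{L:res}(a), the restriction to $L(\A)$ of the associated representation of $\PGL_2\times\PGL_6$ is cuspidal. Its component at $u$ is induced from the sum of the members of $\Pi_{M'}$, where $\hat M'=\hat M\cap\hat L$.

Summing over $s$, we find that $\pi_1$ occurs in $r_MI_G(x)$. By Step 2 it comes from a cuspidal representation. As all the induced representations involved are irreducible, this cuspidal representation is $\pi$.

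\emph{Step 4: restriction.} The same argument gives a cuspidal $\pi'$ attached to $\phi'$. We have $\phi'_u\sim\phi_u$, and at every other place $\phi'_v$ is conjugate to a twist of $\phi_v$ by a character with values in $Z(\hat G)$. So $\pi$ and $\pi'$ have isomorphic restrictions to $E_6^{sc}(\A)$.

On the element $\gamma$ of Step 2, $\phi$ and $\phi'$ take different central values. So $\pi'$ is not a twist of $\pi$ by any $\chi\in\Hom(\Gamma_F,Z(\hat G))$. A self-twist $\chi$ of $\pi$ or $\pi'$ would factor through the image of $\phi$ or $\phi'$, which has no character of order three. Lemma \ref{L:res}(a) finishes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{T1}]
Part (ii) follows from part (i), Proposition \ref{P:yes} and Yu's classification. We prove (i). The group $\hat G_{\rm der}$ is dual to $G/Z(G)^0$, and cusp forms on this quotient are cusp forms on $G$ with trivial character on $Z(G)^0$. So we may assume that $G$ is semisimple. Suppose that $G$ does not fail. We show that $\hat G$ is acceptable.

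By Lemma \ref{L:prod}, no group dual to a connected normal subgroup of $\hat G$ fails. By Examples \ref{X:so}--\ref{X:e6} and the isomorphism $\HSpin_8\cong\SO_8$, every simple normal subgroup of $\hat G$ has type $A$ or $C$, or is $G_2$ or $\SO_{2k+1}$. The last two have trivial center and split off as direct factors. So we may assume that $\hat G=(\prod\hat G_i)/Z$, with $\hat G_i=\SL_{n_i}$, or $\hat G_i=\Sp_{n_i}$ and $n_i\ge4$. For a set $I$ of indices let $Z_I=Z\cap\prod_{i\in I}\hat G_i$. By Lemma \ref{L:pair}, none of the normal subgroups $\hat G_I=(\prod_{i\in I}\hat G_i)/Z_I$ has a pair.

Example \ref{X:odd}, applied to the support of an element of odd prime order, shows that $Z$ is a $2$-group. Call an involution in $Z$ \emph{minimal} if its support $I$ is minimal. It is then the only involution in $Z_I$, and the minimal involutions generate $Z[2]$. By Examples \ref{X:three} and \ref{X:two}, the factors in the support of a minimal involution are one of
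\[\SL_2,\qquad\Sp_4,\qquad\SL_2\times\SL_2,\qquad\SL_{2m}\ \text{with $m\ge5$ prime to $6$}.\]
None of these has a central element of order four. So $Z$ has no element of order four, since its square would be a nontrivial element of $Z[2]$ supported on other factors. Thus $Z=Z[2]$.

If the supports of two distinct minimal involutions meet, they are $\{i,j\}$ and $\{j,k\}$ for three factors $\SL_2$. Then $\hat G_{\{i,j,k\}}$ is the group of Example \ref{X:yu}, which is impossible. So the supports are disjoint, and $\hat G$ is a direct product of groups $\SL_n$, $\Sp_{2n}$, $\SO_3$, $\SO_5$, $\SO_4$ and $\SL_{2m}/\mu_2$. The last are excluded by assumption. Hence $\hat G$ is acceptable by \cite{Yu}.
\end{proof}

\section{The remaining groups}\label{S:rest}

We have not decided the groups $G=\SL_{2m}/\mu_m$ with $m\ge5$ prime to $6$. Their duals $\SL_{2m}/\mu_2$ are unacceptable. However, the homomorphisms that show this in \cite{Yu} are reducible, and cusp forms require irreducible ones. By Lemma \ref{L:pair} and enlargement, it would suffice to find a pair when $m$ is prime. It is possible that none exists for large $m$, and that the expectation is false for these groups.

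\begin{question}
For which primes $p\ge5$ are there irreducible representations $\tau,\tau'$ of dimension $2p$ of a finite group, not twists of each other, with $\tau'(\gamma)\sim\pm\tau(\gamma)$ for every $\gamma$?
\end{question}

The only acceptable indecomposable group missing from Theorem \ref{T1}(ii) is $G_2$. Arthur's conjectural formula predicts that it has generic multiplicity one, and Takanashi \cite{Ta} proves that formula for parameters coming from its endoscopic groups. Our method gives only lower bounds, so it does not address this case.

\end{document}
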